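# Unique products force local indicability in amenable groups and their finite-index amalgams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group acting on a locally finite tree with amenable vertex stabilizers has the unique product property if and only if it is locally indicable. The class includes all amenable groups, so this answers the amenable and crystallographic cases of a question of Kionke and Raimbault. It also includes the groups of Promislow and Carter, where the failure of unique products now follows from finiteness of the abelianization.

## 1. Introduction

A group $G$ has *unique products* if, for all nonempty finite $A,B\subseteq G$, some element has exactly one expression $ab$ with $a\in A$ and $b\in B$. It is *locally indicable* if every nontrivial finitely generated subgroup maps onto $\mathbb Z$. It is *diffuse* if every nonempty finite set $A$ contains an element $a$ such that $\{ga,g^{-1}a\}\not\subseteq A$ for all $g\neq1$. By Burns–Hale [5] and Bowditch [4],

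$$
\text{locally indicable}\Rightarrow\text{left-orderable}\Rightarrow\text{diffuse}\Rightarrow\text{unique products}. \tag{1}
$$

### Previous results

The first torsion-free groups without unique products were constructed by Rips and Segev [19]; see also Steenbock [21]. Promislow [18] showed that the three-dimensional Hantzsche–Wendt group $P=P_1$ is an example, and Gardam [9] later used it to disprove the unit conjecture. Carter [6] proved that all the groups

$$
P_k=\langle a,b\mid ab^{2^k}a^{-1}b^{2^k},\ ba^2b^{-1}a^2\rangle\qquad(k\ge1)
$$

are examples, and that $P_k$ does not contain $P$ for $k>1$. He also found arbitrarily large sets $T\subseteq P_k$ such that $TT$ has no uniquely represented element.

Later examples include the groups of Nielsen and Soelberg [15], a Fibonacci group [7], Gardam's $\tilde A_2$ lattice (see [14]), and residually finite groups all of whose finite-index subgroups contain $P$ [3]. The recent counterexample to the zero-divisor conjecture [16] gives another. Among virtually abelian groups, Dietzel [8], completing work of Acri, Lutowski and Vendramin [1], decided the property for structure groups of involutive Yang–Baxter solutions with at most eight points.

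These results concern particular groups or constructions. The strongest general results for amenable groups reverse the first two arrows of (1). Witte Morris [22] proved that left-orderable amenable groups are locally indicable, and Linnell and Witte Morris [13] extended this to diffuse amenable groups. Kionke and Raimbault [12, Question 1] asked whether a group with unique products can fail to be diffuse. They noted that this was unknown even for crystallographic or amenable groups.

### New results

**Theorem A.** *Let $G$ act on a locally finite tree with amenable vertex stabilizers. Then $G$ has unique products if and only if it is locally indicable. In particular, the four properties in (1) are equivalent for every amenable group.*

The last sentence is the case of a one-point tree. Carter's groups are amalgams of two Klein bottle groups over a subgroup of finite index in both, so they satisfy the hypothesis. Theorem A shows that *every* nontrivial finitely generated group in this class with finite abelianization fails to have unique products.

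We deduce Theorem A from the following statement, which involves no tree.

**Theorem B.** *Let $G$ be a nontrivial finitely generated group with unique products. Suppose that $G$ is generated by amenable subgroups $H_1,\dots,H_r$, and that $N$ is a subgroup of finite index in each $H_j$. Then there is a nonzero homomorphism $N\to\mathbb Q$ that extends to each $H_j$.*

Section 6 gives the following applications.

- A virtually polycyclic group has unique products exactly when it is poly-$\mathbb Z$.
- Dietzel's classification holds for solutions of every finite size.
- Carter's family extends to a three-parameter family of torsion-free groups without unique products, infinitely many of which contain no $P_k$.
- Carter's conclusion about arbitrarily large sets holds in all these groups without unique products.

The proof uses compactness and does not exhibit explicit sets $A,B$. We do not settle the question of Kionke and Raimbault for arbitrary groups.

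### Method

Besides standard facts about amenability and Bass–Serre theory, the proof of the new implication uses one result.

**Polymath's theorem** [17]. *Let $H$ be a group. Suppose that $\ell:H\to[0,\infty)$ satisfies $\ell(xy)\le\ell(x)+\ell(y)$ and $\ell(x^k)=|k|\ell(x)$ for all $x,y\in H$ and $k\in\mathbb Z$. Then $\ell$ vanishes on $[H,H]$.*

We apply unique products to sets of the form $\{1,g_n\}\cdots\{1,g_1\}$. This produces integer-valued height functions on $G$ that are monotone along cosets of prescribed cyclic subgroups. The average slope of such a function in the direction $g$ is automatically homogeneous in $g$, and monotonicity makes it subadditive. Polymath's theorem then supplies the homomorphism. The general plan of combining a compact space of orders with amenability comes from [22, 13].

## 2. Means and negligible sets

In Sections 2–4 we assume the hypotheses of Theorem B. Put

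$$
H_0=N,\qquad d=\max_j[H_j:N],\qquad \Sigma=(H_1\cup\dots\cup H_r)\setminus\{1\}.
$$

Fix a finite symmetric generating set $S\subseteq\Sigma$ of $G$, and let $|g|$ denote word length with respect to $S$.

For a function $\varphi$ on $G$, write $(R_g\varphi)(x)=\varphi(xg)$, so that $R_gR_{g'}=R_{gg'}$. A *mean* is a positive linear functional $\mu$ on the bounded real functions on $G$ with $\mu(1)=1$. For $0\le j\le r$, let $\mathcal M_j$ be the set of means satisfying $\mu\circ R_g=\mu$ for all $g\in H_j$.

Clearly $\mathcal M_j\subseteq\mathcal M_0$. The set $\mathcal M_0$ is nonempty: restrict functions to the amenable group $N$ and apply a right-invariant mean there. For $\mu\in\mathcal M_0$ define

$$
\mu^{(j)}=\frac1{[H_j:N]}\sum_{Nt\in N\backslash H_j}\mu\circ R_t .
$$

This does not depend on the coset representatives. We have $\mu^{(j)}\in\mathcal M_j$ and $\mu^{(0)}=\mu$. Moreover,

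$$
\mu(\varphi)\le d\,\mu^{(j)}(\varphi)\qquad\text{for all bounded }\varphi\ge0. \tag{2}
$$

Call $E\subseteq G$ *negligible* if $\mu(\mathbf 1_E)=0$ for every $\mu\in\mathcal M_0$. Subsets and finite unions of negligible sets are negligible, and $G$ is not negligible.

**Lemma 1.**

(a) *Every right translate of a negligible set is negligible.*

(b) *Let $g\in\Sigma$. If $E\cap Eg^{-k}$ is negligible for every $k\ge1$, then $E$ is negligible.*

*Proof.* (a) Since the $H_j$ generate $G$, it suffices to translate by $g\in H_j$. If $E$ is negligible and $\mu\in\mathcal M_0$, then

$$
\mu(\mathbf 1_{Eg})\le d\,\mu^{(j)}(\mathbf 1_{Eg})=d\,\mu^{(j)}(\mathbf 1_E)=0 .
$$

(b) Choose $j$ with $g\in H_j$, and let $\mu\in\mathcal M_0$. The sets $E,Eg^{-1},\dots,Eg^{-(n-1)}$ have the same $\mu^{(j)}$-measure, and their pairwise intersections are negligible. Thus $\mu^{(j)}(\mathbf 1_E)\le1/n$ for every $n$. Now apply (2). ∎

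## 3. From unique products to height functions

The next lemma is our only use of unique products. The order it provides need not have any invariance.

**Lemma 2.** *For every nonempty finite $A\subseteq G$, there is a total order on $G$ for which the map $G\to G$, $x\mapsto\max(xA)$, is surjective.*

*Proof.* If $B'\subseteq G$ is finite and nonempty, a uniquely represented element $x$ of $B'A^{-1}$ satisfies $|xA\cap B'|=1$. By repeatedly removing such a point of intersection, we can enumerate any finite set $B$ as $b_1,\dots,b_m$ and find $x_1,\dots,x_m$ with

$$
x_iA\cap\{b_i,\dots,b_m\}=\{b_i\}.
$$

Order $G$ so that $b_1<\dots<b_m$ and all of $G\setminus B$ lies below $b_1$. Then $b_i=\max(x_iA)$ for every $i$.

The total orders on $G$ form a compact subset of $\{0,1\}^{G\times G}$. For fixed $b$, the condition that $b=\max(xA)$ for some $x$ is closed, because $x$ must lie in the finite set $bA^{-1}$. We have shown that any finitely many of these conditions can be satisfied together. By compactness, all of them can. ∎

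For a function $f$ from $G$ to a totally ordered set, define

$$
(D_gf)(x)=\max\{f(x),f(xg)\}.
$$

By induction,

$$
(D_{g_n}\cdots D_{g_1}f)(x)=\max f\bigl(x\{1,g_n\}\cdots\{1,g_1\}\bigr). \tag{3}
$$

**Lemma 3.** *Let $g_1,\dots,g_n\in\Sigma$, and let $F\subseteq G$ be finite. There are functions $f_0,\dots,f_n$ from $G$ to a totally ordered set such that, for $1\le i\le n$, we have $f_i=D_{g_i}f_{i-1}$ and the triple*

$$
f_{i-1}(yg_i^{-1}),\quad f_{i-1}(y),\quad f_{i-1}(yg_i) \tag{4}
$$

*is strictly monotone for every $y\in F$.*

*Proof.* Order $G$ by Lemma 2, applied to $A=\{1,g_n\}\cdots\{1,g_1\}$. Let $f_0$ be the identity map of $G$, and put $f_i=D_{g_i}f_{i-1}$. By (3), $f_n$ is surjective. The image of $f_i$ is contained in that of $f_{i-1}$, so every $f_i$ is surjective.

Let

$$
C_i=\{x: f_i(x)=f_i(x')\text{ for some }x'\ne x\},
$$

and let $W_i$ be the set of $y\in G$ for which (4) is not strictly monotone. The set $C_0$ is empty. We show that if $C_{i-1}$ is negligible, then so are $W_i$ and $C_i$. Write $u=f_{i-1}$, $g=g_i$ and $C=C_{i-1}$.

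*Local minima lie in $C$.* We claim that

$$
u(z)\le u(zg)\ \text{ and }\ u(z)\le u(zg^{-1})\quad\Longrightarrow\quad z\in C. \tag{5}
$$

Suppose the inequalities hold and $z\notin C$. Both are then strict, since $g\ne1$. As $f_i$ is surjective, $u(z)=\max\{u(x),u(xg)\}$ for some $x$. The function $u$ takes the value $u(z)$ only at $z$, so $x\in\{z,zg^{-1}\}$. In both cases the maximum exceeds $u(z)$, a contradiction.

*Strict local maxima are negligible.* Put

$$
M=\{y:u(y)>u(yg)\text{ and }u(y)>u(yg^{-1})\}.
$$

Suppose that $y$ and $yg^k$ both lie in $M$, where $k\ge1$. The minimum of $u(yg^l)$ over $0\le l\le k$ is attained at neither endpoint. By (5), $yg^l\in C$ for some $0<l<k$. Hence

$$
M\cap Mg^{-k}\subseteq\bigcup_{0<l<k}Cg^{-l}.
$$

By Lemma 1, $M$ is negligible.

*The set $W_i$ is negligible.* If $y\notin C\cup M$, then $u(y)$ differs from both $u(yg)$ and $u(yg^{-1})$. It is not smaller than both, by (5), and it is not larger than both. Thus $W_i\subseteq C\cup M$.

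*The set $C_i$ is negligible.* Suppose $f_i(x)=f_i(x')$ with $x\ne x'$. Choose $z\in\{x,xg\}$ with $u(z)=f_i(x)$. If $z\notin C$, then also $z\in\{x',x'g\}$, so $\{x,x'\}=\{z,zg^{-1}\}$. It follows that $u(z)\ge u(zg^{\pm1})$. These inequalities are strict because $z\notin C$, so $z\in M$. Therefore

$$
C_i\subseteq(C\cup M)\{1,g^{-1}\},
$$

which completes the induction.

The set $(W_1\cup\dots\cup W_n)F^{-1}$ is negligible, so some $x_0\in G$ lies outside it. The functions $x\mapsto f_i(x_0x)$ have the required properties. ∎

We next replace these functions by integer-valued ones with bounded increments. From now on, *monotone* means nondecreasing or nonincreasing.

**Proposition 4.** *Let $(g_i)_{i\in\mathbb Z}$ be a sequence in $\Sigma$ of period $p\geq1$ in which every element of $S$ occurs. There are functions $h_i:G\to\mathbb Z$ such that, for all $i\in\mathbb Z$:*

- **(H1)** $h_i=D_{g_i}h_{i-1}$;
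- **(H2)** *for every $x\in G$, the function $k\mapsto h_{i-1}(xg_i^k)$ is monotone on $\mathbb Z$;*
- **(H3)** $h_{i+p}=h_i+1$;
- **(H4)** $0\le h_i-h_{i-1}\le1$, *and* $|h_i(xg)-h_i(x)|\le|g|$ *for all $x,g\in G$.*

*Proof.* Let $1\in F_1\subseteq F_2\subseteq\cdots$ be finite sets with union $G$. For each $n\ge1$, apply Lemma 3 to $g_{-n+1},\dots,g_n$ and $F_n$. Denote the resulting functions by $f^n_{-n},\dots,f^n_n$. Strict monotonicity gives $f_0^n(1)\ne f_0^n(g_1)$. Let $c_n$ be the larger of these two values, and put

$$
U_i^n=\{x:f_i^n(x)\ge c_n\}\qquad(|i|\le n).
$$

Pass to a subsequence along which $\mathbf 1_{U_i^n}(x)$ converges for every $i\in\mathbb Z$ and $x\in G$. The limit sets $U_i$ have these properties:

1. $U_i=U_{i-1}\cup U_{i-1}g_i^{-1}$.
2. For every $x$, the function $k\mapsto\mathbf 1_{U_{i-1}}(xg_i^k)$ is monotone on $\mathbb Z$.
3. $U_0$ contains exactly one of $1$ and $g_1$.

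Properties 1 and 3 hold before taking the limit. For property 2, fix a finite interval of integers. For large $n$, the function $k\mapsto f^n_{i-1}(xg_i^k)$ is strictly monotone on that interval. So the limiting indicator is monotone on every finite interval, and hence on $\mathbb Z$.

By property 1, the sets $U_i$ increase with $i$. Given $i$ and $s\in S$, choose $l$ with $i<l\le i+p$ and $g_l=s^{-1}$. Then $U_is\subseteq U_{l-1}s\subseteq U_l\subseteq U_{i+p}$. Consequently

$$
U_i\,g\subseteq U_{i+p|g|}\qquad(g\in G). \tag{6}
$$

Since $U_0\ne\varnothing$, (6) gives $\bigcup_iU_i=G$. If some $x$ belonged to every $U_i$, then (6) would give $xg\in U_0$ for every $g$, contrary to property 3. Thus $\bigcap_iU_i=\varnothing$.

We may therefore define

$$
h_i(x)=\max\{k\in\mathbb Z:x\in U_{i-kp}\},
$$

so that $\{x:h_i(x)\ge k\}=U_{i-kp}$. Property (H3) is immediate, and (H1) follows from property 1 and periodicity. The first part of (H4) holds because $h_{i-1}\le h_i\le h_{i-1+p}$. The second follows from (6), applied to $g$ and $g^{-1}$.

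For (H2), put $w(k)=h_{i-1}(xg_i^k)$. By property 2 and periodicity, each superlevel set of $w$ has a monotone indicator. If $w$ were not monotone, there would be $k,k'$ with $w(k)<w(k+1)$ and $w(k')>w(k'+1)$. Then both $\{l:l\ge k+1\}$ and $\{l:l\le k'\}$ would be superlevel sets of $w$. This is impossible, because superlevel sets are nested. ∎

## 4. Average slopes and the proof of Theorem B

**Proposition 5.** *For every $n\ge1$, there are $s\in S$ and functions $\lambda_j:H_j\to[0,\infty)$, for $0\le j\le r$, such that:*

- **(L1)** $\lambda_j(g^k)=k\lambda_j(g)$ *for $g\in H_j$ and integers $k\ge0$;*
- **(L2)** $\lambda_j(ab)\le\lambda_j(a)+\lambda_j(b)$ *for $a,b\in H_j$ with $|a|,|b|\le n$;*
- **(L3)** $\lambda_j(g)\le d|g|$ *for $g\in H_j$ with $|g|\le n$;*
- **(L4)** $\lambda_0(g)\le d\,\lambda_j(g)$ *for $g\in N$;*
- **(L5)** $\lambda_0(s^{d!})\ge\frac12$.

Note that $s^{d!}\in N$ for every $s\in S$, since one of $s,s^2,\dots,s^d$ lies in $N$.

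*Proof.* **The sequence.** Let $\Sigma_n=\{g\in\Sigma:|g|\le n\}$. This is a finite set containing $S$. Concatenate the following blocks in any order:

- the block $(b,a)$, for every ordered pair $a,b\in\Sigma_n$;
- a block $(s_k,\dots,s_1)$, for every $g\in\Sigma_n$, where $g=s_1\cdots s_k$ with $s_l\in S$ and $k=|g|$.

Let $p$ be the length of the resulting list. Repeat it periodically to obtain a sequence $(g_i)_{i\in\mathbb Z}$ in $\Sigma_n$, and take the functions $h_i$ from Proposition 4.

**Average slopes.** Write $t^+=\max\{t,0\}$. For $\mu\in\mathcal M_j$ and $g\in H_j$, define

$$
\tau_\mu(g)=\lim_{k\to\infty}\frac1k\,\mu\bigl((R_{g^k}h_i-h_i)^+\bigr).
$$

The functions to which $\mu$ is applied are bounded, by (H4). The identity

$$
R_{g^{k+l}}h_i-h_i=R_{g^k}(R_{g^l}h_i-h_i)+(R_{g^k}h_i-h_i)
$$

and the invariance of $\mu$ show that $\mu((R_{g^k}h_i-h_i)^+)$ is subadditive in $k$. So the limit exists and equals the infimum over $k$. It does not depend on $i$, because any two of the $h_i$ differ by a bounded function.

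The definition gives $\tau_\mu(g^k)=k\tau_\mu(g)$ for $k\ge0$. Taking $k=1$ in the infimum gives

$$
\tau_\mu(g)\le\mu(D_gh_i-h_i)\qquad\text{for every }i. \tag{7}
$$

By (H2), for fixed $x$ the increments of $k\mapsto h_{i-1}(xg_i^k)$ are all nonnegative or all nonpositive. Together with (H1), this yields

$$
(R_{g_i^k}h_{i-1}-h_{i-1})^+=\sum_{l=0}^{k-1}R_{g_i^l}(h_i-h_{i-1}).
$$

Therefore

$$
\tau_\mu(g_i)=\mu(h_i-h_{i-1})\qquad\text{if }g_i\in H_j\text{ and }\mu\in\mathcal M_j. \tag{8}
$$

If $g=g_{i+k}\cdots g_{i+1}$, then $D_gh_i\le h_{i+k}$ by (3) and (H1). So (7) gives

$$
\tau_\mu(g)\le\sum_{l=i+1}^{i+k}\mu(h_l-h_{l-1})
\qquad\text{if }g=g_{i+k}\cdots g_{i+1}\in H_j\text{ and }\mu\in\mathcal M_j. \tag{9}
$$

The individual factors in (9) need not belong to $H_j$.

**Subadditivity.** Let $\mu\in\mathcal M_j$ and $a,b\in H_j\cap\Sigma_n$. Apply (9) to the block $(b,a)$, and evaluate its two terms by (8). This gives

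$$
\tau_\mu(ab)\le\tau_\mu(a)+\tau_\mu(b). \tag{10}
$$

The same inequality is trivial if $a=1$ or $b=1$.

**Normalization.** Put

$$
\sigma=\sup\{\tau_\mu(s):1\le j\le r,\ s\in S\cap H_j,\ \mu\in\mathcal M_j\}.
$$

By (H4), $\sigma\le1$. For each $l$, choose $j(l)\geq1$ with $g_l\in H_{j(l)}$. By (2) and (8), every $\mu\in\mathcal M_0$ satisfies

$$
\mu(h_l-h_{l-1})\le d\,\tau_{\mu^{(j(l))}}(g_l). \tag{11}
$$

When $g_l\in S$, the right side is at most $d\sigma$. Applying (9) to the blocks of the second kind, we obtain

$$
\tau_\mu(g)\le d|g|\sigma\qquad(g\in H_j,\ |g|\le n,\ \mu\in\mathcal M_j). \tag{12}
$$

Every $g_l$ has length at most $n$, so (12) bounds the right side of (11) by $d^2n\sigma$ for all $l$. For any $\mu\in\mathcal M_0$, (H3) now gives

$$
1=\mu(h_p-h_0)=\sum_{l=1}^p\mu(h_l-h_{l-1})\le p\,d^2n\sigma .
$$

Hence $\sigma>0$.

Choose $j_*\geq1$, $s\in S\cap H_{j_*}$ and $\mu\in\mathcal M_{j_*}$ with $\tau_\mu(s)\ge\sigma/2$. Define

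$$
\lambda_j(g)=\sigma^{-1}\tau_{\mu^{(j)}}(g)\qquad(g\in H_j,\ 0\le j\le r).
$$

Property (L1) is the homogeneity of $\tau$. Properties (L2), (L3) and (L4) follow from (10), (12) and (2), respectively. Finally, $\lambda_0(s^{d!})=d!\,\tau_\mu(s)/\sigma\ge\frac12$. ∎

**Proof of Theorem B.** Apply Proposition 5 for every $n$. Since $S$ is finite, we may pass to a subsequence on which $s$ is constant. Since $G$ is countable, (L3) allows us to pass to a further subsequence on which all the $\lambda_j$ converge pointwise. The limits, still denoted $\lambda_j$, satisfy (L1)–(L5) with no restrictions on word length.

Put $\ell_j(g)=\lambda_j(g)+\lambda_j(g^{-1})$. This function is subadditive and satisfies $\ell_j(g^k)=|k|\ell_j(g)$ for all $k\in\mathbb Z$. By Polymath's theorem, it vanishes on $[H_j,H_j]$.

The set $Z=\{g\in N:\ell_0(g)=0\}$ is a subgroup of $N$. By (L4), it contains $N\cap[H_j,H_j]$ for every $j$. In particular it contains $[N,N]$, so $N/Z$ is an abelian group. This group is torsion-free by homogeneity, and it is nontrivial by (L5). Thus $(N/Z)\otimes\mathbb Q\neq0$, and there is a nonzero homomorphism $\chi:N\to\mathbb Q$ vanishing on $Z$.

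For each $j$, the map $\chi$ factors through the image of $N$ in $H_j/[H_j,H_j]$. Since $\mathbb Q$ is divisible, it extends to $H_j/[H_j,H_j]$, and hence to $H_j$. ∎

## 5. Proof of Theorem A

Local indicability implies unique products by (1). Conversely, suppose that $G$ has unique products. The hypotheses pass to subgroups, so we may assume that $G$ is nontrivial and finitely generated. We must map $G$ onto $\mathbb Z$.

Subdivide the tree so that $G$ acts without inversions. The stabilizer of a new vertex has an amenable subgroup of index at most two, so it is amenable.

Next choose a vertex $v$ and a finite generating set. The $G$-translates of the paths from $v$ to its images under the generators form an invariant subtree $\mathcal T$ with finite quotient. By Bass–Serre theory [20, §I.5.4], $G$ is the fundamental group of a finite graph of groups with underlying graph $G\backslash\mathcal T$.

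If this graph is not a tree, then $G$ maps onto its fundamental group, which is a nontrivial free group. So $G$ maps onto $\mathbb Z$.

Otherwise, lift the graph to a finite subtree $Y\subseteq\mathcal T$, and let $H_1,\dots,H_r$ be the stabilizers of the vertices of $Y$. Then $G$ is the amalgam of the $H_j$ along the stabilizers of the edges of $Y$. Each $H_j$ permutes a finite ball containing $Y$, so $N=\bigcap_jH_j$ has finite index in each $H_j$.

Theorem B gives homomorphisms $\chi_j:H_j\to\mathbb Q$ with a common nonzero restriction to $N$. Since $N$ has finite index in $H_i\cap H_j$ and $\mathbb Q$ is torsion-free, $\chi_i$ and $\chi_j$ agree on $H_i\cap H_j$. They therefore define a nonzero homomorphism $G\to\mathbb Q$. Its image is finitely generated, hence infinite cyclic. ∎

## 6. Applications

### Polycyclic and crystallographic groups

**Corollary 6.** *A virtually polycyclic group has unique products if and only if it is poly-$\mathbb Z$. In particular, a nontrivial Bieberbach group fails to have unique products if its abelianization is finite or its holonomy group is not solvable.*

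*Proof.* Virtually polycyclic groups are amenable, so Theorem A applies. Poly-$\mathbb Z$ groups are locally indicable. Conversely, a nontrivial locally indicable virtually polycyclic group maps onto $\mathbb Z$. The kernel is again locally indicable and virtually polycyclic, with smaller Hirsch length. Induction shows that the group is poly-$\mathbb Z$, as in [12]. For the last assertion, a nontrivial poly-$\mathbb Z$ group is solvable and has infinite abelianization. ∎

For every prime $p$, Hiller and Sah [11] show that $(\mathbb Z/p)^2$ is the holonomy group of a Bieberbach group with finite abelianization. Corollary 6 therefore gives Bieberbach groups without unique products whose holonomy has odd order.

### Structure groups

**Corollary 7.** *The structure group of a finite involutive nondegenerate set-theoretic solution of the Yang–Baxter equation has unique products if and only if the solution has finite multipermutation level.*

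*Proof.* The structure group is virtually abelian [10]. It is left-orderable if and only if the solution has finite multipermutation level [2, Theorem 2.1]. Apply Theorem A. ∎

This solves the problem posed in the introduction of [8], where the result is proved for solutions with at most eight points.

### An extension of Carter's family

Let $q\ge2$ and $m,n\ge1$. Put $\zeta=e^{2\pi i/q}$, $\mathcal O=\mathbb Z[\zeta]$ and $N=\mathcal O\oplus\mathcal O$. Define cyclic extensions $H_1=\langle N,a\rangle$ and $H_2=\langle N,b\rangle$ by

$$
\begin{aligned}
a(u,v)a^{-1}&=(u,\zeta v), & a^{qm}&=(1,0),\\
b(u,v)b^{-1}&=(\zeta u,v), & b^{qn}&=(0,1).
\end{aligned}
$$

Each of the two automorphisms of $N$ has order $q$ and fixes the prescribed power. So these extensions exist, and they contain $N$ with indices $qm$ and $qn$. Set

$$
\Gamma(q,m,n)=H_1*_NH_2 .
$$

For $q=2$ this group is

$$
\langle a,b\mid ab^{2n}a^{-1}b^{2n},\ ba^{2m}b^{-1}a^{2m}\rangle,
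$$

so $P_k=\Gamma(2,1,2^{k-1})$.

**Corollary 8.** *Every $\Gamma(q,m,n)$ is torsion-free and fails to have unique products. If $qmn$ is odd, then no nontrivial element is conjugate to its inverse, so the group contains no Klein bottle group and no $P_k$. The groups $\Gamma(p,1,1)$, for $p$ prime, are pairwise non-isomorphic.*

*Proof.* Write $\Gamma=\Gamma(q,m,n)$, and decompose $\mathcal O=\mathbb Z\cdot1\oplus\mathcal O'$ as an abelian group. Each $H_j$ is isomorphic to $\mathcal O'\times(\mathcal O\rtimes_\zeta\mathbb Z)$ and is therefore torsion-free. Hence the amalgam $\Gamma$ is torsion-free.

The Bass–Serre tree of $\Gamma$ is locally finite, with virtually abelian vertex stabilizers. The image of $N$ in the abelianization of $\Gamma$ is a quotient of the finite group $(\mathcal O/(1-\zeta)\mathcal O)^2$. Since $a$ and $b$ have powers in $N$, the abelianization is finite. By Theorem A, $\Gamma$ does not have unique products.

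For a prime $p$, the ring $\mathcal O/(1-\zeta)\mathcal O$ with $q=p$ has order $p$. Thus the abelianization of $\Gamma(p,1,1)$ is a $p$-group, and it maps onto $(\mathbb Z/p)^2$. This distinguishes these groups.

Now let $qmn$ be odd, and suppose $gxg^{-1}=x^{-1}$. We use the fact that an element inverted by an automorphism of odd order has trivial square. Consider the images $\bar g,\bar x$ in

$$
\Gamma/N\cong(\mathbb Z/qm)*(\mathbb Z/qn),
$$

and suppose $\bar x\ne1$. In the Bass–Serre tree of this free product, $\bar x$ either fixes a unique vertex or translates along an axis. In the first case $\bar g$ fixes that vertex. In the second it reflects the axis, and again fixes a vertex. So $\bar g$ has odd order, and $\bar x^2=1$. This is impossible, since the free product has no involutions.

Therefore $x\in N$. The group $\Gamma$ acts on $N$ through a group of odd order $q^2$, so $x^2=1$ and hence $x=1$. ∎

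### Large sets

Carter's statement about arbitrarily large sets holds in all these examples, by an elementary observation.

**Proposition 9.** *If $G$ does not have unique products, then every nonempty finite $F\subseteq G$ is contained in a finite set $T$ such that $TT$ has no uniquely represented element.*

*Proof.* Choose nonempty finite $A,B$ with no unique product. After translating $A$ on the left and $B$ on the right, we may assume $1\in A\cap B$. Put $T=BFA\supseteq F$. Given $bfa$ and $b'f'a'$ in $T$, write $ab'=a''b''$ with $a''\in A\setminus\{a\}$ and $b''\in B$. Then

$$
(bfa)(b'f'a')=(bfa'')(b''f'a'),
$$

and the two first factors are different. ∎
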